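# Multiphase geometric optics for quasilinear hyperbolic boundary value problems at arbitrary frequencies: small divisors and glancing layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly stable quasilinear hyperbolic boundary value problems with a quasi-periodic boundary forcing of amplitude $O(\varepsilon)$ and wavelength $O(\varepsilon)$. We assume that the glancing points of the system are of order two, as they are in gas dynamics, and we assume nothing about the frequencies. These may be resonant, glancing, or arbitrarily well approximated by glancing ones. We prove that the exact solution exists on a time interval that depends neither on $\varepsilon$ nor on the frequencies. We then prove that it is described in $L^\infty$ by a unique leading profile, which contains in general a nonlinear boundary layer of width $\sqrt\varepsilon$. The main observation is that the small divisors of the problem, however small, gather in a bounded number of clusters. This yields a maximum norm estimate with polynomial loss, without any Diophantine condition.

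## 1. Introduction

This paper deals with weakly nonlinear oscillations generated at the boundary of a half-space by several phases. Two questions have to be answered in order to justify geometric optics in this setting. Does the exact solution live for a time independent of the wavelength $\varepsilon$, although its Sobolev norms blow up as $\varepsilon\to0$? Is it close to the solution of a profile system?

For the Cauchy problem, the linear theory is due to Lax [La], the quasilinear theory with one phase to Guès [Gu], and the multiphase theory to Hunter, Majda and Rosales [HMR] and Joly, Métivier and Rauch [JMR]. For *semilinear* boundary value problems, Williams justified multiphase expansions in $L^2$, with glancing modes allowed [W1]. In [W2] he described the glancing boundary layer, and showed that the lifespan can tend to zero when glancing modes of order at least three are present. Waves grazing a convex obstacle are studied in [WW].

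For *quasilinear* problems with one boundary phase, the uniform lifespan is due to Williams [W3]. The leading term was justified by Coulombel, Guès and Williams [CGW] and by Hernandez [He], in both cases away from the glancing set. The case of several phases was taken up by Kilque [Ki], whose work is our starting point. He constructs a leading profile under four structural assumptions and four assumptions on the frequencies. The latter exclude glancing frequencies, impose a Diophantine lower bound on the distance to the glancing set, forbid resonances between incoming and outgoing modes, and constrain the remaining resonances. The lifespan of the exact solution and the convergence are left open in [Ki], where the exclusion of glancing frequencies is described as hard to avoid.

We answer both questions under the structural assumptions alone, with strict hyperbolicity relaxed to constant multiplicity. Theorem 4.1 gives a lifespan that is uniform in $\varepsilon$ and in the frequencies. Theorem 4.2 gives the profile and the convergence in $L^\infty$. To our knowledge, the result is new even for a single wavetrain when its frequency is glancing.

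The difficulty is the following. The Kreiss estimate controls an $L^2$ norm in the normal variable $x_d$, whereas the nonlinearity requires an $L^\infty$ norm. A mode with normal group velocity $v$ concentrates in a layer of width $v$, and the Green function is of size $1/v$ there. Without a Diophantine condition, $v$ has no lower bound in terms of the index of the mode. The problem thus contains infinitely many layers of unrelated widths, which are coupled by a term that loses one derivative.

The proof has three steps. First, since the glancing set is algebraic, the widths attached to the modes of index at most $\Lambda$ lie in a *bounded* number of intervals of the form $[\Lambda^{-C}\ell,\ell]$. The lengths $\ell$ are not controlled, but their number is. Second, we apply the Kreiss estimate in windows whose sizes lie in the gaps between these intervals. This gives an estimate without loss, in a norm that is equivalent to the maximum norm up to a factor $\Lambda^C$, and that estimate is enough to solve the nonlinear problem. Third, we show that the distance $\rho$ from the exact solution to the space of all profiles satisfies $\rho\le2\rho^{3/2}$. It therefore vanishes, and the profile is obtained without any analysis of resonances.

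Several tools come from elsewhere. The singular system is that of [JMR, W3], and the three-scale ansatz is that of [W2]. The determinant argument of Lemma 5.3 is of a kind familiar in Diophantine approximation. Lemma 5.5 is a version with several scales of the commutator proof of Wiener's lemma [Sj, SS], whose polynomial form is studied in [FSS]. The two frequency cutoffs of Section 6 and the quadratic gain of Section 7 are in the spirit of the Nash–Moser method.

Section 2 states the assumptions and Section 3 introduces the function spaces. The main results are in Section 4. Section 5 contains the linear analysis, Section 6 the construction of the exact solution, and Section 7 the justification of the profile. Two technical proofs are given in the appendix.

Unless stated otherwise, constants $c,C,C_1,\dots$ depend only on the system and on the number of phases. They never depend on $\varepsilon$ or on the frequencies. Dependence on a Sobolev index is shown by a subscript, as in $C_s$.

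## 2. Notations and assumptions

### 2.1. Presentation of the problem

Let $d\ge2$. We write $z=(t,y,x_d)$, $z'=(t,y)$, $\partial_0=\partial_t$, and
$$\omega_T=(-\infty,T]\times\mathbb R^{d-1},\qquad \Omega_T=\omega_T\times\mathbb R_+ .$$
For $0<\varepsilon\le1$ we consider
$$
\begin{cases}
L(u^\varepsilon,\partial_z)u^\varepsilon:=\partial_tu^\varepsilon+\sum_{j=1}^dA_j(u^\varepsilon)\partial_ju^\varepsilon=0&\text{in }\Omega_T,\\
Bu^\varepsilon|_{x_d=0}=\varepsilon\,G(z',\boldsymbol\zeta\cdot z'/\varepsilon)&\text{on }\omega_T,\\
u^\varepsilon=0&\text{for }t<0 .
\end{cases}\tag{2.1}
$$
The real $N\times N$ matrices $A_j$ are smooth on a neighborhood $\mathcal O$ of $0\in\mathbb R^N$, and $B$ is a real $p\times N$ matrix. The real function $G(z',\theta)$, $\theta\in\mathbb T^m$, vanishes for $t<0$. Written without argument, $A_j$ means $A_j(0)$.

The tuple $\boldsymbol\zeta=(\zeta_1,\dots,\zeta_m)$ consists of $m\ge1$ **arbitrary** vectors of $\mathbb R^d$. After rescaling $\varepsilon$ and $G$, we assume $|\zeta_k|\le1$. We set $\boldsymbol\zeta\cdot z'=(\zeta_k\cdot z')_k$ and $\mathbf n\cdot\boldsymbol\zeta=\sum n_k\zeta_k$ for $\mathbf n\in\mathbb Z^m$. For $0\le j\le d-1$, the vector $\zeta^j\in\mathbb R^m$ collects the $j$-th components of the $\zeta_k$.

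**Assumption 1** (Noncharacteristic boundary). *The matrix $A_d(u)$ is invertible for $u\in\mathcal O$.*

We put $A_0=I$ and $\tilde A_j(u)=A_d(u)^{-1}A_j(u)$.

### 2.2. Hyperbolicity

**Assumption 2** (Constant multiplicity). *For $u\in\mathcal O$ and $(\eta,\xi)\in\mathbb R^d\setminus\{0\}$, the matrix $\sum_{j<d}\eta_jA_j(u)+\xi A_d(u)$ is diagonalizable, with real eigenvalues of constant multiplicities.*

At $u=0$ we write this matrix as $-\sum_k\tau_k(\eta,\xi)\pi_k(\eta,\xi)$, where the distinct functions $\tau_k$ and the spectral projectors $\pi_k$ are real analytic. A frequency $\alpha=(\tau,\eta,\xi)\ne0$ is *characteristic* if $\tau=\tau_k(\eta,\xi)$ for some $k$. We then set
$$\pi_\alpha=\pi_k(\eta,\xi),\qquad X_\alpha=\partial_t-\nabla_\eta\tau_k\cdot\nabla_y-\partial_\xi\tau_k\,\partial_d .$$
Lax's lemma states that $\pi_\alpha L(0,\partial_z)\pi_\alpha=X_\alpha\pi_\alpha$. The frequency $\alpha$ is *incoming*, *outgoing* or *glancing* according as $\partial_\xi\tau_k$ is negative, positive or zero. We set $\pi_0=I$, and $\pi_\alpha=0$ for noncharacteristic $\alpha\neq0$.

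### 2.3. The uniform Kreiss–Lopatinskii condition

Let $\Xi$ be the set of $\zeta=(\sigma,\eta)\ne0$ with $\sigma=\tau-i\gamma$, $\gamma\ge0$ and $\eta\in\mathbb R^{d-1}$. Put
$$\mathcal A(\zeta)=-iA_d^{-1}\Big(\sigma I+\sum_{j<d}\eta_jA_j\Big).$$
For $\gamma>0$ this matrix has no imaginary eigenvalue. Its stable subspace $E_-(\zeta)$ extends continuously to $\Xi$ [Kr, Me1].

**Assumption 3** (Uniform stability). *For all $\zeta\in\Xi$, the map $B:E_-(\zeta)\to\mathbb C^p$ is an isomorphism.*

Its inverse $\mathcal B(\zeta)$ is continuous and homogeneous of degree zero, hence bounded. Assumption 3 persists for $u$ near $0$. The only result on variable coefficient problems that we use is the following one; see [Kr, Me1, Me2] and [BS, Chapter 9].

**Theorem 2.1.** *Under Assumptions 1–3, there are $c_0>0$, $\gamma_0\ge1$ and $C$ with the following property. Let $v$ be real, with $\|v\|_{W^{1,\infty}(\mathbb R^d\times\mathbb R_+)}\le c_0$. Let $\gamma\ge\gamma_0$ and $f,g\in e^{\gamma t}L^2$. Then the problem $L(v,\partial_z)u=f$, $Bu|_{x_d=0}=g$ has a unique solution $u\in e^{\gamma t}L^2$, and*
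$$\|e^{-\gamma t}u\|_{L^2}\le C\big(\gamma^{-1}\|e^{-\gamma t}f\|_{L^2}+\gamma^{-1/2}\|e^{-\gamma t}g\|_{L^2}\big).$$
*If $f$ and $g$ vanish for $t<0$, so does $u$.*

Our last assumption is Assumption 4 of [Ki]. It concerns the operator and not the data. By [W2], some restriction of this kind is already needed for semilinear problems.

**Assumption 4** (Glancing of order two). *If $\partial_\xi\tau_k(\eta,\xi)=0$, then $\partial_\xi^2\tau_k(\eta,\xi)\ne0$.*

**Example 2.2.** Consider the Euler equations, isentropic or not, near a state with velocity $\mathbf u$ and sound speed $c$, where $\mathbf u_d\notin\{0,\pm c\}$. The functions $\tau_k$ are $-\mathbf u\cdot(\eta,\xi)$ and $-\mathbf u\cdot(\eta,\xi)\pm c|(\eta,\xi)|$. The first one has no glancing point. For the other two, glancing forces $\eta\ne0$, and then $\partial_\xi^2\tau_k=\pm c|\eta|^2/|(\eta,\xi)|^3\ne0$. Our results thus apply to every uniformly stable boundary condition $B$, for instance to the one considered in [Ki], for all frequencies.

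## 3. Functional framework

### 3.1. Tangential spaces

Let $\mathcal H^s=H^s(\mathbb R^d\times\mathbb T^m)$, with norm $|\cdot|_s$. The norm of $L^q(\mathbb R_+;\mathcal H^s)$ is denoted by $\|\cdot\|_{q,s}$, and the variable in $\mathbb R_+$ is $x=x_d$. The index $s=0$ is omitted. Thus, for a function $W$ of $(z,\theta)$, the expression $|W|$ denotes a scalar function of $x$.

We fix an integer $s_*>(d+m)/2+1$. The variable dual to $(z',\theta)$ is $\kappa=(\tau,\eta,\mathbf n)$. For $\Lambda\ge2$, we denote by $\Pi_\Lambda$ the orthogonal projector on $\{|\kappa|\le\Lambda\}$. We denote by $S_\Lambda$ the multiplier with symbol $\min(1,(2-2|\kappa|/\Lambda)_+)$.

### 3.2. Spaces of profiles

For a Hilbert space $H$, let $AP(H)$ be the uniform closure of the finite sums $\sum a_\xi e^{i\xi\psi}$, with $\xi\in\mathbb R$ and $a_\xi\in H$. Let $C_0$ denote continuous functions on $[0,\infty)$ that tend to zero at infinity.

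**Definition 3.1.** The space $\mathcal P(H)$ consists of the triples
$$\mathcal U=\big(U^{\rm osc}(x,\psi),\,U^{\rm gl}(Z,\psi),\,U^{\rm ev}(\psi)\big)\in C_0(AP(H))\times C_0(AP(H))\times C_0(H).$$
Its norm is the sum of the three supremum norms. We set
$$\mathcal U^\varepsilon(x)=U^{\rm osc}(x,x/\varepsilon)+U^{\rm gl}(x/\sqrt\varepsilon,x/\varepsilon)+U^{\rm ev}(x/\varepsilon).$$
When $H$ is the space of functions in $H^s(\omega_T\times\mathbb T^m)$ that vanish for $t<0$, we write $\mathcal P_{s,T}$.

A profile is determined by its trace $\mathcal U^\varepsilon$, because
$$\tfrac17\|\mathcal U\|\le\limsup_{\varepsilon\to0}\ \sup_x\|\mathcal U^\varepsilon(x)\|_H\le\|\mathcal U\|.\tag{3.1}$$
Indeed, an almost periodic function has the same supremum on every half-line. Fixing $x>0$ therefore bounds $U^{\rm osc}$ by the upper limit. Fixing $x/\sqrt\varepsilon$ then bounds $U^{\rm gl}$ by twice this quantity, and fixing $x/\varepsilon$ bounds $U^{\rm ev}$ by four times it.

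A bounded real-bilinear map $\mathfrak b$ between Hilbert spaces acts on profiles as follows. With $U_0=U^{\rm osc}|_{x=0}$ and $V_0=V^{\rm osc}|_{x=0}$, we set
$$
\begin{aligned}
\mathfrak b(\mathcal U,\mathcal V)^{\rm osc}&=\mathfrak b(U^{\rm osc},V^{\rm osc}),\\
\mathfrak b(\mathcal U,\mathcal V)^{\rm gl}&=\mathfrak b(U_0+U^{\rm gl},V_0+V^{\rm gl})-\mathfrak b(U_0,V_0),
\end{aligned}
$$
and we define the evanescent part by
$$\mathfrak b(\mathcal U,\mathcal V)^{\rm ev}=\big[\mathfrak b(U_1+U^{\rm ev},V_1+V^{\rm ev})-\mathfrak b(U_1,V_1)\big],$$
where $U_1=U_0+U^{\rm gl}|_{Z=0}$ and $V_1=V_0+V^{\rm gl}|_{Z=0}$. By uniform continuity,
$$\mathfrak b(\mathcal U^\varepsilon,\mathcal V^\varepsilon)=\mathfrak b(\mathcal U,\mathcal V)^\varepsilon+o(1)\quad\text{uniformly in }x.\tag{3.2}$$

## 4. Ansatz and main results

We look for $u^\varepsilon(z)=\varepsilon U^\varepsilon(z,\boldsymbol\zeta\cdot z'/\varepsilon)$, where $U^\varepsilon$ solves the singular system
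$$\partial_dU+\sum_{j=0}^{d-1}\tilde A_j(\varepsilon U)\big(\partial_j+\varepsilon^{-1}\zeta^j\cdot\partial_\theta\big)U=0,\qquad BU|_{x_d=0}=G,\qquad U|_{t<0}=0.\tag{4.1}$$

**Theorem 4.1** (Uniform lifespan). *Let Assumptions 1–4 hold. There is $s_0$, depending only on the system and on $m$, with the following property. Let $s\ge s_0$ be an integer, and let $G\in\mathcal H^{2s}$ vanish for $t<0$. Then there is $T>0$ such that, for all $\varepsilon\in(0,1]$ and all $\boldsymbol\zeta$ with $|\zeta_k|\le1$, system (4.1) has a solution $U^\varepsilon$ in*
$$C_0\big(\mathbb R_+;H^s(\omega_T\times\mathbb T^m)\big),$$
*bounded independently of $\varepsilon$ and $\boldsymbol\zeta$. The function $u^\varepsilon$ is the unique solution of (2.1) in $W^{1,\infty}\cap H^1(\Omega_T)$ with values in a compact subset of $\mathcal O$. It satisfies*
$$\varepsilon^{-1}\|u^\varepsilon\|_{L^\infty(\Omega_T)}+\|\nabla_zu^\varepsilon\|_{L^\infty(\Omega_T)}\le C_s.$$

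In particular, the frequencies may depend on $\varepsilon$ in Theorem 4.1. We now fix them and describe the limit.

For a profile $\mathcal U$, let $U^{\rm osc}_{\mathbf n,\xi}(z)$ and $U^{\rm gl}_{\mathbf n,\xi}(z',Z)$ be the coefficients of $e^{i\mathbf n\cdot\theta+i\xi\psi}$. Let $U^{\rm ev}_{\mathbf n}(z',\psi)$ be the coefficient of $e^{i\mathbf n\cdot\theta}$. Put $\alpha=(\mathbf n\cdot\boldsymbol\zeta,\xi)$. The *linear profile system* with source $\mathcal F$ and boundary datum $G$ is the following, in the sense of distributions:
$$\pi_\alpha U^{\rm osc}_{\mathbf n,\xi}=U^{\rm osc}_{\mathbf n,\xi},\qquad\pi_\alpha L(0,\partial_z)U^{\rm osc}_{\mathbf n,\xi}=\pi_\alpha A_dF^{\rm osc}_{\mathbf n,\xi};\tag{4.2a}$$
$$
\begin{cases}
\pi_\alpha U^{\rm gl}_{\mathbf n,\xi}=U^{\rm gl}_{\mathbf n,\xi},\quad\big(X_\alpha+\frac i2\partial_\xi^2\tau_k\,\partial_Z^2\big)U^{\rm gl}_{\mathbf n,\xi}=\pi_\alpha A_dF^{\rm gl}_{\mathbf n,\xi}&\text{if $\alpha$ is glancing},\\
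U^{\rm gl}_{\mathbf n,\xi}=0&\text{otherwise};
\end{cases}\tag{4.2b}
$$
$$\partial_\psi U^{\rm ev}_{\mathbf n}=\mathcal A(\mathbf n\cdot\boldsymbol\zeta)U^{\rm ev}_{\mathbf n};\tag{4.2c}$$
$$B\big(U^{\rm osc}+U^{\rm gl}+U^{\rm ev}\big)|_{x_d=Z=\psi=0}=G.\tag{4.2d}$$
The *nonlinear profile system* is (4.2) with $\mathcal F=-Q(\mathcal U,\mathcal U)$, where
$$Q(V,W)=\sum_{j=0}^{d-1}\big(d\tilde A_j(0)\cdot V\big)\,\zeta^j\cdot\partial_\theta W.$$

**Theorem 4.2** (Justification). *In Theorem 4.1, $s_0$ and $T$ can be chosen so that the following holds for every $\boldsymbol\zeta$. The nonlinear profile system has a unique solution $\mathcal U\in\mathcal P_{s-1,T}$, and*
$$\lim_{\varepsilon\to0}\ \sup_{x_d\ge0}\|U^\varepsilon-\mathcal U^\varepsilon\|_{H^{s-1}(\omega_T\times\mathbb T^m)}=0.$$
*Consequently $u^\varepsilon(z)=\varepsilon\,\mathcal U^\varepsilon(z,\boldsymbol\zeta\cdot z'/\varepsilon)+o(\varepsilon)$ in $L^\infty(\Omega_T)$.*

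**Remark 4.3.** If no $(\mathbf n\cdot\boldsymbol\zeta,\xi)$ is glancing, then $U^{\rm gl}=0$. After multiplying $U^{\rm ev}$ by a cutoff in $x_d$, we recover the profile system of [Ki]. Theorem 4.2 solves and justifies it without Assumptions 6–8 of that paper.

**Remark 4.4.** Suppose that the layer consists of the harmonics of one simple glancing frequency $\alpha$, and that these do not resonate with the trace of $U^{\rm osc}$. Write $U^{\rm gl}=a(z',Z,\Theta)\,r$, with $\Theta=\mathbf n\cdot\theta+\xi\psi$ and $\pi_\alpha r=r$. Then (4.2b) is the Khokhlov–Zabolotskaya equation
$$\partial_\Theta\big(X_\alpha a+c_\alpha\,a\,\partial_\Theta a\big)=\tfrac12\partial_\xi^2\tau_k\,\partial_Z^2a,$$
where $c_\alpha$ is the self-interaction coefficient.

## 5. The linearized singular problem

### 5.1. The $L^2$ estimate

For $\gamma\ge\gamma_0$, put $D_j=\zeta^j\cdot\partial_\theta+\varepsilon(\partial_j+\gamma\delta_{j0})$ and
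$$\mathcal L_V=\partial_d+\varepsilon^{-1}\sum_{j=0}^{d-1}\tilde A_j(\varepsilon V)D_j=\mathcal L_0+P_V,\qquad P_V=\sum_{j=0}^{d-1}b_j(V)D_j.$$
The functions $b_j(V)=\varepsilon^{-1}(\tilde A_j(\varepsilon V)-\tilde A_j(0))$ vanish at $0$ and are smooth, uniformly in $\varepsilon$.

We call $V$ *admissible* if it is real and
$$\|V\|_{\infty,s_*}+\|\varepsilon\partial_dV\|_{\infty,s_*-1}\le\delta_0.$$
Here $\delta_0$ is so small that all the functions $v(z)=\varepsilon V(z,\theta_0+\boldsymbol\zeta\cdot z'/\varepsilon)$, $\theta_0\in\mathbb T^m$, satisfy $\|v\|_{W^{1,\infty}}\le c_0$.

The change of variables $\theta=\theta_0+\boldsymbol\zeta\cdot z'/\varepsilon$ preserves the measure. It turns $\mathcal L_V$ into $e^{-\gamma t}A_d(v)^{-1}L(v,\partial_z)e^{\gamma t}$, with $\theta_0$ as a parameter. Applying Theorem 2.1 and integrating in $\theta_0$, we obtain
$$\|W\|_2\le C\gamma^{-1}\|\mathcal L_VW\|_2+C|BW(0)|\tag{5.1}$$
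for every $W\in L^2$ such that the right-hand side is finite.

For $g\in\mathcal H^{s_*}$, the problem $\mathcal L_VW=0$, $BW(0)=g$ is solved in the same way. The solutions given by Theorem 2.1 are weakly continuous in $\theta_0$ by uniqueness, hence measurable. If $g$ is real and vanishes for $t<0$, the same is true of $W$.

### 5.2. The Green function

On the Fourier side, $\mathcal L_0=\partial_x-\mathcal A(\zeta)$ with
$$\zeta=(\tau-i\gamma,\eta)+\mathbf n\cdot\boldsymbol\zeta/\varepsilon.\tag{5.2}$$
Let $\Phi$ be the decaying fundamental solution of this operator on $\mathbb R$. It equals $e^{x\mathcal A}$ times the stable projector for $x>0$, and $-e^{x\mathcal A}$ times the unstable projector for $x<0$.

The unique bounded solution of $\mathcal L_0W=F$, $BW(0)=g$ is $W=RF+R^bg$. Here $R^b=e^{x\mathcal A}\mathcal B$, and $R$ has the kernel
$$R_\zeta(x,x')=\Phi(x-x')-e^{x\mathcal A(\zeta)}\mathcal B(\zeta)B\,\Phi(-x').\tag{5.3}$$

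We describe the spectrum of $\mathcal A(\zeta)$ in a conic neighborhood of a real point $\underline\zeta$ of norm one. It splits into a group of eigenvalues away from the imaginary axis, with total projector $P_e$, and one group near each imaginary eigenvalue $i\underline\xi_j$ of $\mathcal A(\underline\zeta)$, with total projector $P_j$. These projectors are continuous and bounded.

Let $k$ be such that $\underline\tau=\tau_k(\underline\eta,\underline\xi_j)$. For complex $\xi$ near $\underline\xi_j$,
$$(i\xi-\mathcal A(\zeta))^{-1}=-i\,\frac{\pi_k(\eta,\xi)A_d}{\sigma-\tau_k(\eta,\xi)}+\text{a holomorphic function of }\xi.$$
A simple root $\xi$ of $\sigma=\tau_k(\eta,\xi)$ thus gives a semisimple eigenvalue $i\xi$, with spectral projector
$$-\pi_k(\eta,\xi)A_d\,/\,\partial_\xi\tau_k(\eta,\xi).\tag{5.4}$$

In a nonglancing group there is one root, and it satisfies $|\operatorname{Im}\xi_j|\ge c\gamma$. It is stable in the incoming case and unstable in the outgoing case.

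In a glancing group, Assumption 4 and the Morse lemma give
$$\tau_k(\eta,\xi)=\tau_j^g(\eta)\pm w(\eta,\xi)^2,$$
where $w$ is a real analytic coordinate replacing $\xi$. The critical value $\tau^g_j$ is homogeneous of degree one and Lipschitz. For $\gamma>0$, the equation $\pm w^2=\sigma-\tau_j^g(\eta)$ has two opposite roots, with $|\operatorname{Im}w|\ge\gamma/(2|w|)$. Since $\operatorname{Im}\xi$ is comparable to $\operatorname{Im}w$, we obtain one stable root $\xi_j^-$ and one unstable root $\xi_j^+$. Their projectors satisfy $P_j^-+P_j^+=P_j$. With
$$v_j=\big(|\sigma-\tau_j^g(\eta)|/|\zeta|\big)^{1/2}\le C,$$
homogeneity and (5.4) give
$$|\xi_j^+-\xi_j^-|\simeq v_j|\zeta|,\qquad|P_j^\pm|\le C/v_j,\qquad|\operatorname{Im}\xi_j^\pm|\ge c\gamma/v_j.\tag{5.5}$$

Write also $\xi_j^-$ for the root of an incoming group. For $h\in E_-(\zeta)$, the vector $P_jh$ is an eigenvector for $i\xi_j^-$, or zero. Hence
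$$e^{x\mathcal A}h=\sum_{j\text{ incoming or glancing}}e^{i\xi_j^-x}P_jh+e^{x\mathcal A}P_eh.\tag{5.6}$$
Letting $\zeta\to\underline\zeta$, we also see that $E_-(\underline\zeta)$ is the direct sum of the strictly stable subspace of $\mathcal A(\underline\zeta)$ and of the ranges of the $\pi_\alpha$, for the incoming and glancing $\alpha=(\underline\zeta,\underline\xi_j)$.

Define the finite set
$$\mathcal V(\zeta)=\{1\}\cup\big\{|\lambda-\lambda'|/|\zeta|:\ \lambda\ne\lambda'\text{ eigenvalues of }\mathcal A(\zeta)\big\}.$$

**Lemma 5.1.** *Let $\gamma\ge1$, and let $\zeta'-\zeta$ be real with $|\zeta'-\zeta|\le\sqrt d$. Then $|e^{x\mathcal A(\zeta)}\mathcal B(\zeta)|\le Ce^{-cx}$ for $x\geq 0$, and*
$$|R_\zeta(x,x')|\le C\sum_{v\in\mathcal V(\zeta')}v^{-1}e^{-c|x-x'|/v}.$$

*Proof.* By compactness it suffices to work in finitely many conic neighborhoods. Near a point with $\gamma>0$ only the group $P_e$ is present, so we consider a neighborhood of the type just described.

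The first bound follows from (5.6). By (5.5),
$$|\Phi(x)|\le Ce^{-c|x|}+C\sum_jv_j^{-1}e^{-c|x|/v_j},$$
where the sum is over the glancing groups. In the second term of (5.3), all contributions are $O(e^{-c(x+x')})$, except possibly those of the projectors $P_j^+$. For these we use the identity $\mathcal BBP_j^+=\mathcal BBP_j-P_j^-$, which holds because $P_j^-$ takes values in $E_-$. It gives
$$e^{x\mathcal A}\mathcal BB\,e^{-i\xi_j^+x'}P_j^+=O(e^{-c(x+x')})-e^{i\xi_j^-x-i\xi_j^+x'}P_j^-.$$
This proves the bound with $v$ ranging over $1$ and the numbers $v_j(\zeta)$.

If $|\zeta|$ is bounded, then $v_j(\zeta)\simeq1$, because $\gamma\ge1$. If $|\zeta|$ is large, then $\zeta'$ lies in a slightly larger neighborhood, which we may assume to be still of the above type. The quantity $|\sigma-\tau_j^g(\eta)|$ is Lipschitz and at least $1$, so $v_j(\zeta)\simeq v_j(\zeta')$. By (5.5), this number is comparable to an element of $\mathcal V(\zeta')$. ∎

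### 5.3. Clustering of the small divisors

For a finite set $\mathcal S\subset(0,\infty)$, put
$$k_{\mathcal S}(x)=\sum_{\ell\in\mathcal S}\ell^{-1}e^{-|x|/\ell}.$$

**Proposition 5.2.** *There are $J$ and $C$ with the following property. For all $\Lambda\ge2$, $\gamma\ge1$, $\varepsilon$ and $\boldsymbol\zeta$, there is a set $\mathcal S$ with at most $J$ elements such that*
$$\|R(x,x')\Pi_\Lambda\|_{\mathcal H\to\mathcal H}\le\Lambda^Ck_{\mathcal S}(x-x').$$
*In particular, $R\Pi_\Lambda$ and its adjoint have norm at most $\Lambda^C$ on $L^\infty(\mathbb R_+;\mathcal H)$.*

The proof rests on the following fact, in which the coefficients of the polynomial play no role.

**Lemma 5.3.** *Let $P$ be a complex polynomial of degree at most $k$ in $r$ variables. Let $D=\binom{k+r}r$, $\Lambda\ge1$ and $K=D\cdot D!\,\Lambda^{kD}$. The nonzero numbers $|P(q)|$, for $q\in\mathbb Z^r$ with $|q|_\infty\le\Lambda$, are covered by at most $D$ intervals $[\ell/K,\ell]$.*

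*Proof.* We may assume that some value is nonzero. Choose $q_0$ maximizing $|P|$. As long as possible, choose $q_{i+1}$ maximizing $|P|$ among the points where $0<|P|<|P(q_i)|/K$. The intervals $[|P(q_i)|/K,|P(q_i)|]$ cover the set, so it suffices to show that $q_D$ does not exist.

Suppose that it does. The $D+1$ vectors $(q_i^a)_{|a|\le k}\in\mathbb Z^D$ are linearly dependent, and their entries are at most $\Lambda^k$. By Cramer's rule they satisfy a nontrivial relation with integer coefficients $|a_i|\le D!\,\Lambda^{kD}$. Hence $\sum a_iP(q_i)=0$. If $i$ is the first index with $a_i\ne0$, then
$$|P(q_i)|\le\sum_{j>i}|a_j|\,|P(q_j)|<|P(q_i)|,$$
a contradiction. ∎

*Proof of Proposition 5.2.* Call a set *sparse* if it is covered by at most $C$ intervals $[\Lambda^{-C}\ell,\ell]$, for a constant $C$ in the sense of our convention. Finite unions, quotients and fixed powers of sparse sets are sparse. Multiplying the elements by factors comparable to $1$ also preserves sparseness.

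For $|\kappa|\le\Lambda$, let $\zeta'$ be obtained from (5.2) by rounding $(\tau,\eta)$ to the nearest integer point. Then $\zeta'$ is an affine function of a point $q\in\mathbb Z^{d+m}$ with $|q|_\infty\le\Lambda+1$. Since $|\zeta'|^2$ is a polynomial in $q$, the values of $|\zeta'|$ form a sparse set by Lemma 5.3.

The differences of eigenvalues of $\mathcal A(\zeta')$ are the roots of the characteristic polynomial $\sum_lc_l(q)Y^l$ of $\mathcal A(\zeta')\otimes I-I\otimes\mathcal A(\zeta')$. Each $c_l$ is a polynomial of degree at most $N^2$. At a root $Y\ne0$, the two largest terms $|c_lY^l|$ are nonzero and comparable. Thus
$$|Y|\simeq|c_l(q)/c_{l'}(q)|^{1/(l'-l)}\quad\text{for some }l<l'.$$
By Lemma 5.3, the union of all the sets $\mathcal V(\zeta')$ is sparse.

For $v\in[\Lambda^{-C}\ell,\ell]$ we have $v^{-1}e^{-c|x|/v}\le\Lambda^C\ell^{-1}e^{-c|x|/\ell}$. Lemma 5.1 and Plancherel's theorem conclude the proof. ∎

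### 5.4. A priori estimate in the maximum norm

A norm $[\cdot]$ on $L^\infty(\mathbb R_+)$ is *monotone* if $|h|\le|h'|$ implies $[h]\le[h']$. For a function $W$ with values in $\mathcal H$, we write $[W]$ for $[\,|W|\,]$.

**Proposition 5.4.** *There are constants $C$ and $C_1$ with the following property. Let $\Lambda\ge2$ and $\gamma_0\le\gamma\le\gamma_0\Lambda$. For every $\varepsilon$ and $\boldsymbol\zeta$, there is a monotone norm $[\cdot]_\Lambda$ such that*
$$\Lambda^{-C_1}\|h\|_{L^\infty}\le[h]_\Lambda\le\|h\|_{L^\infty}\tag{5.7}$$
*and such that, for all admissible $V$ and all $W\in W^{1,\infty}(\mathbb R_+;\Pi_\Lambda\mathcal H)$,*
$$[W]_\Lambda\le C\gamma^{-1}[\mathcal L_VW]_\Lambda+C\Lambda|BW(0)|.\tag{5.8}$$

The essential point is that no power of $\Lambda$ multiplies $\mathcal L_VW$ in (5.8). We use a scalar lemma, which is proved in Appendix A.1. Functions on $\mathbb R_+$ are extended by zero, and we set
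$$k_{\mathcal S,\chi}h(x)=\int k_{\mathcal S}(x-x')\,|\chi(x)-\chi(x')|\,h(x')\,dx'.$$

**Lemma 5.5.** *Let $\mathcal S$ have at most $J$ elements, and let $K\ge K_0(J)$. There is a monotone norm with*
$$K^{-(4J+2)J}\|h\|_{L^\infty}\le[h]\le\|h\|_{L^\infty}$$
*and the following property. Let $w,f\ge0$ be bounded functions on $\mathbb R_+$ such that*

1. *$w\le f+K\,k_{\mathcal S}*(w+f)$;*
2. *$\|\chi w\|_{L^2}\le\|\chi f\|_{L^2}+K\|k_{\mathcal S,\chi}(w+f)\|_{L^2}$ for all compactly supported Lipschitz functions $\chi$.*

*Then $[w]\le3[f]$.*

*Proof of Proposition 5.4.* On $\Pi_\Lambda\mathcal H$, the operator $P_V$ has norm at most $C\Lambda$. By Lemma 5.1, subtracting $R^bBW(0)$ from $W$ reduces the proof to the case $BW(0)=0$.

Put $F=\mathcal L_VW$ and $H=\mathcal L_0W=F-P_VW$. Then $H$ takes values in $\Pi_\Lambda\mathcal H$ and $W=RH$. With $w=|W|$ and $f=C\gamma^{-1}|F|$, we have $|H|\le C\Lambda(w+f)$. Condition 1 follows from Proposition 5.2, with $K$ a power of $\Lambda$.

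For condition 2, let $W_\chi=R(\chi H)$ and $E=W_\chi-\chi W$. Since $E=R(\chi H)-\chi RH$, we have
$$|E|\le\Lambda^Ck_{\mathcal S,\chi}|H|.$$
Moreover $BW_\chi(0)=0$, and
$$\mathcal L_VW_\chi=\chi H+P_VW_\chi=\chi F+P_VE.$$
Applying (5.1) to $W_\chi$ gives
$$\|\chi W\|_2\le\|W_\chi\|_2+\|E\|_2\le C\gamma^{-1}\|\chi F\|_2+C\Lambda\|E\|_2.$$
This is condition 2. The set $\mathcal S$ and the number $K$ do not depend on $V$, so Lemma 5.5 gives the result. ∎

## 6. Construction of the exact solution

### 6.1. Reduction to small data

We take $\gamma=\gamma_0$, and we fix a real $\phi\in C_c^\infty(\mathbb R)$ with $\phi(t)=e^{\gamma t}$ on $[0,1]$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$g=e^{-\gamma t}\chi(t/T)\,G.$$
Since $G$ vanishes for $t<0$, the Poincaré inequality in $t$ shows that $|g|_{2s}\to0$ as $T\to0$. Given $\delta>0$, we can thus choose $T\le1$ so that $|g|_{2s}\le\delta$. We solve
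$$\mathcal L_{\phi W}W=0,\qquad BW(0)=g,\qquad W|_{t<0}=0\tag{6.1}$$
for all $t\in\mathbb R$. Then $U^\varepsilon=e^{\gamma t}W$ solves (4.1) for $t\le T$.

We use weights that stop growing at frequency $M\ge2$. Let $w=w_{r,M}$ be the Fourier multiplier with symbol $\min(\langle\kappa\rangle,M)^r$. The next lemma is proved in Appendix A.2.

**Lemma 6.1.** *Let $r\ge0$ be an integer. Let $S$ be $S_\Lambda$ or the identity, and let $\partial$ be a Fourier multiplier with symbol $O(\langle\kappa\rangle)$. Uniformly in $M$ and $\Lambda$,*
$$|[Sw,b]\,\partial W|\le C_r\big(|b|_{s_*}|wW|+|wb|\,|W|_{s_*}\big),\tag{6.2}$$
$$|[Sw,b]\,\partial W|\le C_r|b|_{s_*+r}\,|wW|.\tag{6.3}$$
*If $W$ is real and $|W|_{s_*}$ is small, then $|w\,b_j(\phi W)|\le C_r|wW|$.*

### 6.2. The iterative scheme

**Proposition 6.2.** *Let $s\ge\max(2s_*+1,\,2C_1+3)$, and let $\delta$ be small, depending on $s$. For all $\varepsilon$ and $\boldsymbol\zeta$, problem (6.1) has a real solution $W\in C_0(\mathbb R_+;\mathcal H^s)$ such that $\phi W$ is admissible and*
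$$\|W\|_{\infty,s}+\|W\|_{2,s+1}\le C_s\delta.$$

*Proof.* Let $W^0=0$ and $V^k=\phi W^k$, and define $W^{k+1}$ by
$$\mathcal L_{V^k}W^{k+1}=0,\qquad BW^{k+1}(0)=g.$$
For $M\in\{2,4,8,\dots\}$, set
$$Y_M^k=S_{M^2}\,w_{2s,M}W^k,\qquad y_k(M)=[Y^k_M]_{M^2},$$
$$\mathsf A_k=\sup_MM^{-2}y_k(M),\qquad a_k=\|W^k\|_{\infty,s}.$$

We first record two inequalities. By (5.7), the part of $W^k$ with $M/2\le\langle\kappa\rangle\le M$ has norm at most $C_sM^{-s}M^{2C_1}y_k(M)$ in $L^\infty\mathcal H^s$. Since $s\ge2C_1+3$, summing over $M$ gives
$$a_k\le C_s\mathsf A_k.\tag{6.4}$$
Next, $M^{2s}\le2^s\langle\kappa\rangle^s$ on the support of $1-S_{M^2}$. Hence, pointwise in $x$,
$$|w_{2s,M}W^k|\le|Y_M^k|+C_sa_k.\tag{6.5}$$

We prove by induction that
$$\mathsf A_k+\|W^k\|_{2,s+1}\le C^*\delta.$$
The constant $C^*$ will depend on $s$, and $\delta$ is chosen afterwards so that $C^*\delta$ is small. Assume the bound at rank $k$. Then $a_k$ is small by (6.4). The equation for $W^k$ gives $\|\varepsilon\partial_dW^k\|_{\infty,s-1}\le C_sa_k$. So $V^k$ is admissible, and $W^{k+1}\in L^2$ is well defined, real, and zero for $t<0$.

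*Regularity for fixed $\varepsilon$.* Apply (5.1) to $w_{r,M}W^{k+1}$ with $r=s_*+1$. By (6.3) and the inequality $s\ge2s_*+1$, the commutator is absorbed by the left-hand side. Letting $M\to\infty$ gives $W^{k+1}\in L^2\mathcal H^{s_*+1}$. The equation then gives $\partial_dW^{k+1}\in L^2\mathcal H^{s_*}$, so that $W^{k+1}\in L^\infty\mathcal H^{s_*}$.

We repeat the argument with $r=s+1$, now using (6.2) and the last assertion of Lemma 6.1. This yields
$$\|W^{k+1}\|_{2,s+1}\le C_s\delta+C_s\|W^{k+1}\|_{\infty,s_*}\|W^k\|_{2,s+1}.\tag{6.6}$$
Using the equation again, we find $\partial_dW^{k+1}\in L^2\mathcal H^s$. Thus $a_{k+1}$ is finite, with a bound that may so far depend on $\varepsilon$.

*Uniform bound.* By Lemma 6.1 and (6.5), we have pointwise in $x$
$$|\mathcal L_{V^k}Y_M^{k+1}|\le C_s\big(a_k|Y_M^{k+1}|+a_{k+1}|Y_M^k|+a_ka_{k+1}\big).$$
Proposition 5.4 with $\Lambda=M^2$, together with the monotonicity of the norm, gives
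$$y_{k+1}(M)\le C_s\big(a_k\,y_{k+1}(M)+a_{k+1}\,y_k(M)+a_ka_{k+1}\big)+CM^2\delta.$$
We absorb the first term, divide by $M^2$, and use (6.4). The result is
$$\mathsf A_{k+1}\le C_s(a_{k+1}\mathsf A_k+\delta)<\infty.$$
Now $a_{k+1}\le C_s\mathsf A_{k+1}$ and $\mathsf A_k$ is small, so $\mathsf A_{k+1}\le2C_s\delta$. This constant does not depend on $C^*$. With (6.6), the induction closes.

*Convergence.* The difference $W^{k+1}-W^k$ has zero boundary datum, and
$$\mathcal L_{V^k}(W^{k+1}-W^k)=(P_{V^{k-1}}-P_{V^k})W^k.$$
By (5.1),
$$\|W^{k+1}-W^k\|_2\le Ca_k\|W^k-W^{k-1}\|_2.$$
The sequence therefore converges in $L^2$. For fixed $\varepsilon$ it is bounded in $L^2\mathcal H^{s+1}\cap H^1(\mathbb R_+;\mathcal H^s)$. Its limit belongs to this space, solves (6.1), and satisfies the stated bounds. ∎

*Proof of Theorem 4.1.* Existence and the bounds on $u^\varepsilon$ follow from Proposition 6.2, the equation, and Sobolev embedding.

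Let $u'$ be another solution, and let $T'<T$. Let $\chi(t)$ equal $1$ for $t\le T'$ and vanish near $T$. The function $e=\chi(u^\varepsilon-u')$ satisfies $Be|_{x_d=0}=0$ and
$$|L(u^\varepsilon,\partial_z)e|\le C'|e|+|\chi'|\,|u^\varepsilon-u'|,$$
where $C'$ depends on $u'$. We apply Theorem 2.1 with $v(z)=\varepsilon\phi W(z,\boldsymbol\zeta\cdot z'/\varepsilon)$. For large $\gamma$ it gives $\|e^{-\gamma t}e\|_{L^2}=O(e^{-\gamma T'})$. Hence $e=0$ for $t<T'$. ∎

## 7. Justification of the leading profile

From now on $\boldsymbol\zeta$ is fixed. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in $x$. We denote by $(4.2)_\gamma$ the system (4.2) posed for $z'\in\mathbb R^d$, with $\partial_t$ replaced by $\partial_t+\gamma$.

### 7.1. The constant coefficient problem

**Lemma 7.1.** *Fix $\gamma\ge1$ and $\Lambda\ge2$. Let $\mathcal F\in\mathcal P(\Pi_\Lambda\mathcal H)$ and $g\in\Pi_\Lambda\mathcal H$. Then $(4.2)_\gamma$, with data $\mathcal F$ and $g$, has a unique solution $\mathcal W\in\mathcal P(\Pi_\Lambda\mathcal H)$, and*
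$$R\mathcal F^\varepsilon+R^bg=\mathcal W^\varepsilon+o(1).$$
*Moreover, if $R^*$ is the $L^2$ adjoint of $R$, then $R^*\mathcal F^\varepsilon=\mathcal V^\varepsilon+o(1)$ for some $\mathcal V\in\mathcal P(\Pi_\Lambda\mathcal H)$.*

*Proof.* We fix $\kappa=(\tau,\eta,\mathbf n)$ and put $\beta=\mathbf n\cdot\boldsymbol\zeta$. For a characteristic $\alpha=(\beta,\xi_j)$, let $\sigma_j=\tau-i\gamma-\nabla_\eta\tau_k\cdot\eta$. Here the derivatives of $\tau_k$ are evaluated at $\alpha$. On the Fourier side, the operators in $(4.2\text a)_\gamma$ and $(4.2\text b)_\gamma$ are
$$i\sigma_j-\partial_\xi\tau_k\,\partial_x\qquad\text{and}\qquad i\sigma_j+\tfrac i2\partial_\xi^2\tau_k\,\partial_Z^2.\tag{7.1}$$

*Uniqueness.* Suppose that the data vanish and that $\beta\ne0$. Boundedness in $x$ forces the outgoing amplitudes to vanish. The glancing amplitudes of $U^{\rm osc}$ vanish because $\sigma_j\ne0$. The incoming amplitudes, the amplitudes of $U^{\rm gl}$, and $U^{\rm ev}_{\mathbf n}$ are decaying exponentials, so they are determined by their traces. These traces lie in the different summands of $E_-(\beta)$ described after (5.6), and their sum is in $\ker B$. They vanish by Assumption 3. If $\beta=0$, only $U^{\rm osc}_{\mathbf n,0}$ remains, and it vanishes by Assumption 3 at $(\tau-i\gamma,\eta)$.

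*Expansion of $\Phi$.* Let $\beta\ne0$, and apply Section 5.2 near $\beta$ to the frequency (5.2). A nonglancing root equals
$$\xi_j/\varepsilon+\sigma_j/\partial_\xi\tau_k+O(\varepsilon).$$
The glancing roots are
$$\xi_j^\mp=\xi_j/\varepsilon\pm\mu_j/\sqrt\varepsilon+O(1),\qquad\tfrac12\partial_\xi^2\tau_k\,\mu_j^2=\sigma_j,\quad\operatorname{Im}\mu_j>0.$$
The group $P_e$ contributes $O(e^{-c_\beta|x|/\varepsilon})$ to $\Phi$. By (5.4) we obtain, up to an error tending to zero in $L^1(\mathbb R)$,
$$\Phi(x)=\sum_{j\text{ nonglancing}}e^{i\xi_jx/\varepsilon}e_j(x)+\sum_{j\text{ glancing}}e^{i\xi_jx/\varepsilon}\,\varepsilon^{-1/2}e_j(x/\sqrt\varepsilon).$$
Here $e_j$ is $\pi_\alpha A_d$ times the decaying fundamental solution of the first operator in (7.1) if $j$ is nonglancing, and of the second one if $j$ is glancing. In the glancing case,
$$e_j(Z)=-\frac{e^{i\mu_j|Z|}}{\mu_j\,\partial_\xi^2\tau_k}\,\pi_\alpha A_d,\qquad\int_{\mathbb R}e_j=\frac{\pi_\alpha A_d}{i\sigma_j}.$$
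If $\beta=0$, then $\Phi$ does not depend on $\varepsilon$, and it is treated below as one nonglancing term with $\xi_j=0$.

*Convolution with the source.* By Proposition 5.2, (3.1) and density, it suffices to treat sources of the form
$$e^{i\xi x/\varepsilon}f(x),\qquad e^{i\xi x/\varepsilon}f(x/\sqrt\varepsilon),\qquad f(x/\varepsilon),$$
with $f\in C_c^\infty([0,\infty))$, multiplied by an element of $\Pi_\Lambda\mathcal H$. We extend them by zero and convolve with the $j$-th term of $\Phi$.

For the third type of source the result is $O(\sqrt\varepsilon)$. The same holds for the second type if $j$ is nonglancing. If $\xi\ne\xi_j$, an integration by parts shows that the result is $o(1)$. In the remaining cases it equals $e^{i\xi_jx/\varepsilon}$ times one of the following functions, up to $o(1)$, where $Z=x/\sqrt\varepsilon$:

- $(e_j*f)(x)$, for the first type and $j$ nonglancing;
- $(e_j*f)(Z)$, for the second type and $j$ glancing;
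- $\big(\int_{\mathbb R}e_j\big)f(x)-\big(\int_Z^\infty e_j\big)f(0)$, for the first type and $j$ glancing.

In the last case, the second term is a multiple of $e^{i\mu_jZ}$, which solves the homogeneous layer equation. Thus $\Phi*\mathcal F^\varepsilon$ has a profile, and this profile solves (4.2a)–(4.2c) with $\partial_t+\gamma$ in place of $\partial_t$.

*Boundary correction.* It remains to add $e^{x\mathcal A}\mathcal Bh^\varepsilon$, where $h^\varepsilon=\hat g-B(\Phi*\mathcal F^\varepsilon)(0)$ converges. If $\beta=0$, this term has a limit that solves the homogeneous equation (4.2a). If $\beta\neq0$, we use (5.6), the expansions of the roots, and the continuity of $\mathcal B$, $P_j$ and $P_e$ at $\beta$. They show that this term has a profile solving the homogeneous equations. The sum of the two profiles satisfies (4.2d).

All remainders are uniform for $|\kappa|\le\Lambda$, and the profile depends continuously on $(\tau,\eta)$. Plancherel's theorem gives the first assertion.

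*The adjoint.* The function $\Psi=R^*F$ is the bounded solution of
$$-\partial_x\Psi-\mathcal A^*\Psi=F,\qquad\Psi(0)\in(\ker B)^\perp.$$
Substitute $\Psi=A_d^T\Psi_1$, reverse $t$, and change the sign of the time component of each $\zeta_k$. This yields a problem of the same form for the operator $\partial_t-\sum A_j^T\partial_j$, which satisfies Assumptions 1, 2 and 4 at $u=0$. The stable subspace of $-\mathcal A^*$ is $E_-^\perp$, and
$$E_-^\perp\oplus(\ker B)^\perp=\mathbb C^N\quad\text{on all of }\Xi.$$
So Assumption 3 holds as well, and the first assertion applies. ∎

### 7.2. The exact solution has a profile

Let $\mathcal X$ be the Banach space of bounded families $(W^\varepsilon)_{0<\varepsilon\le1}$ in $L^\infty(\mathbb R_+;\mathcal H)$, modulo the families that tend to zero. Its norm is $\|W\|=\limsup_{\varepsilon\to0}\|W^\varepsilon\|_\infty$. Let $\mathcal Y$ be the subspace of the families $(\mathcal W^\varepsilon)$ with $\mathcal W\in\mathcal P(\mathcal H)$. It is closed by (3.1). Put $\mathcal X_\Lambda=\Pi_\Lambda\mathcal X$ and $\mathcal Y_\Lambda=\Pi_\Lambda\mathcal Y$.

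We return to $\gamma=\gamma_0$ and set $q=\phi\,Q$. Let $W=(W^\varepsilon)$ be the family given by Proposition 6.2. Since $P_{\phi W}W=q(W,W)+O(\varepsilon)$, we have
$$\Pi_\Lambda W+R\Pi_\Lambda q(W,W)=R^b\Pi_\Lambda g\qquad\text{in }\mathcal X,\quad\text{for all }\Lambda\geq 2.\tag{7.2}$$

**Proposition 7.2.** *If $s$ is large enough and $\delta$ is small enough, depending on $s$, then $W\in\mathcal Y$.*

*Proof.* We take $\delta$ so small that $\|W^\varepsilon\|_{\infty,s}\le2^{-s}$. The exponents $C$ below then do not depend on $s$. Let $\rho=\operatorname{dist}(W,\mathcal Y)\le2^{-s}$, and suppose that $\rho>0$.

Fix $\Lambda\ge2$. For a family $V$ bounded in $L^\infty\mathcal H^{s_*}$, and for $D$ with values in $\Pi_\Lambda\mathcal H$, set
$$\mathbb T_VD=D+R\Pi_{2\Lambda}\big(q(V,D)+q(D,V)\big),\qquad\mathbb M_V=\mathbb T_V^*\mathbb T_V.$$
The adjoint is taken in $L^2$ for each $\varepsilon$, with $\mathbb T_V$ regarded as a map from $L^2(\Pi_\Lambda\mathcal H)$ to $L^2(\Pi_{2\Lambda}\mathcal H)$. The operator $\mathbb T_V$ is the linearization of (7.2). We pass to $\mathbb M_V$ in order to work with an operator from one space to itself.

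*Step 1: a lower bound in $L^2$.* Let $Y=\mathbb T_WD$ and $D'=D-Y$. Then $BD'(0)=0$, and
$$\mathcal L_{\phi W}D'=(1-\Pi_{2\Lambda})q(W,D)-\Pi_{2\Lambda}q(D,W)+\big(P_{\phi W}D-q(W,D)\big)-P_{\phi W}Y.$$
Only frequencies of $\phi W$ of size at least $\Lambda$ contribute to the first term. The first two terms are thus bounded by $C|W|_{s_*}|D|$. The third is bounded by $C\varepsilon\Lambda|D|$, and the fourth by $C\Lambda|Y|$. For small $\delta$ and $\varepsilon$, estimate (5.1) gives $\|D'\|_2\le\frac12\|D\|_2+C\Lambda\|Y\|_2$. Therefore
$$\|D\|_2\le C\Lambda\|\mathbb T_WD\|_2,\qquad\text{that is,}\qquad\mathbb M_W\ge c\Lambda^{-2}.$$

*Step 2: a lower bound in $L^\infty$.* We have $k_{\mathcal S}*k_{\mathcal S}\le Ck_{2\mathcal S}$. By Proposition 5.2, $\mathbb M_W-I$ is therefore an integral operator whose kernel is bounded by $\Lambda^Ck_{2\mathcal S}$.

Let $\nu\ge0$, let $D$ be bounded, and put $F=(\mathbb M_W+\nu)D$. Then
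$$|D|\le|F|+\Lambda^Ck_{2\mathcal S}*|D|.$$
Applying Step 1 to $\chi D$, we also get
$$c\Lambda^{-2}\|\chi D\|_2\le\|(\mathbb M_W+\nu)\chi D\|_2\le\|\chi F\|_2+\Lambda^C\big\|k_{2\mathcal S,\chi}|D|\big\|_{L^2}.$$
Lemma 5.5, with $w=|D|$ and $f=C\Lambda^2|F|$, yields
$$\|D\|\le\Lambda^C\|(\mathbb M_W+\nu)D\|\qquad\text{for }D\in\mathcal X_\Lambda,\ \nu\ge0.\tag{7.3}$$

*Step 3: inversion on profiles.* Choose $\overline W\in\mathcal Y$ with $\|W-\overline W\|\le2\rho$, and put $V=\Pi_\Lambda\overline W$. In $L^\infty\mathcal H^{s_*}$, the difference $V-W$ is asymptotically at most $C\Lambda^{s_*}(\rho+\Lambda^{-s})$. Hence there is $C_2$ such that, if
$$\Lambda^{C_2}(\rho+\Lambda^{-s})\le1,\tag{7.4}$$
then (7.3) holds for $\mathbb M_V$ too, with a larger exponent.

By (3.2) and Lemma 7.1, $\mathbb T_V$ maps $\mathcal Y_\Lambda$ into $\mathcal Y_{2\Lambda}$, and $\mathbb T_V^*$ maps $\mathcal Y_{2\Lambda}$ into $\mathcal Y_\Lambda$. The operators $\mathbb M_V+\nu$ on $\mathcal Y_\Lambda$ are bounded below uniformly in $\nu\geq0$, and they are onto for large $\nu$. By the method of continuity, $\mathbb M_V$ maps $\mathcal Y_\Lambda$ onto itself. Combining this with the lower bound on $\mathcal X_\Lambda$, we obtain
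$$\operatorname{dist}(D,\mathcal Y)\le\Lambda^C\operatorname{dist}(\mathbb M_VD,\mathcal Y)\le\Lambda^{C'}\operatorname{dist}(\mathbb T_VD,\mathcal Y),\qquad D\in\mathcal X_\Lambda.\tag{7.5}$$

*Step 4: the quadratic gain.* Take $D=\Pi_\Lambda W-V$, so that $\|D\|\le2\rho$. By bilinearity,
$$\mathbb T_VD=\big[\Pi_\Lambda W+R\Pi_{2\Lambda}q(\Pi_\Lambda W,\Pi_\Lambda W)\big]-\big[V+R\Pi_{2\Lambda}q(V,V)\big]-R\Pi_{2\Lambda}q(D,D).$$
By (7.2) with $2\Lambda$, the first bracket is within $\Lambda^{C-s}$ of $R^b\Pi_{2\Lambda}g$, which belongs to $\mathcal Y$. The second bracket belongs to $\mathcal Y$. The last term has norm at most $\Lambda^C\rho^2$.

Since $\rho\le\operatorname{dist}(D,\mathcal Y)+\Lambda^{-s}$, estimate (7.5) gives, after increasing $C_2$,
$$\rho\le\Lambda^{C_2}(\rho^2+\Lambda^{-s})\qquad\text{whenever (7.4) holds}.$$
Let $s\ge4C_2$ and choose $\Lambda=\rho^{-2/s}\geq 2$. Then $\Lambda^{C_2}\le\rho^{-1/2}$ and $\Lambda^{-s}=\rho^2$. Condition (7.4) holds, and we obtain $\rho\le2\rho^{3/2}$. This is impossible for $0<\rho<1/4$. ∎

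### 7.3. The profile equations and their uniqueness

*Proof of Theorem 4.2.* By Proposition 7.2, $W^\varepsilon=\mathcal W^\varepsilon+o(1)$ in $L^\infty\mathcal H$ for some $\mathcal W\in\mathcal P(\mathcal H)$. By (3.1), $\mathcal W$ is real and vanishes for $t<0$.

The uniform bound in $\mathcal H^s$ and (3.1) show that $(\Pi_\Lambda\mathcal W)_\Lambda$ is a Cauchy family in $\mathcal P(\mathcal H^{s-1})$. So $\mathcal W$ belongs to this space, and the convergence holds in $L^\infty\mathcal H^{s-1}$.

By (7.2), (3.2) and Lemma 7.1, $\Pi_\Lambda\mathcal W$ solves $(4.2)_\gamma$ with source $-\Pi_\Lambda q(\mathcal W,\mathcal W)$ and datum $\Pi_\Lambda g$. We let $\Lambda\to\infty$. It follows that $\mathcal U=e^{\gamma_0t}\mathcal W$ solves the nonlinear profile system for $t\le T$, and that the convergence stated in the theorem holds.

It remains to prove uniqueness. Let $\mathcal U'\in\mathcal P_{s-1,T}$ be another solution. Let $t_0\geq0$ be the largest time up to which $\mathcal U'=\mathcal U$, and suppose that $t_0<T$. Put $h=(T-t_0)/3$. Let $\chi(t)$ equal $1$ for $t\le t_0+h$ and $0$ for $t\ge t_0+2h$.

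From now on $\gamma$ is a large parameter. Constants may depend on $\mathcal U'$, $h$ and $s$, but not on $\gamma$ or $\Lambda$. The profile
$$\mathcal D=e^{-\gamma(t-t_0)}\chi\,(\mathcal U-\mathcal U')$$
has norm at most $C\gamma^{s-1}$ in $\mathcal P(\mathcal H^{s-1})$. It solves $(4.2)_\gamma$ with zero boundary datum and source
$$\mathcal F=-Q(\phi\mathcal W,\mathcal D)-Q(\mathcal D,\mathcal U')+e^{-\gamma(t-t_0)}\chi'A_d^{-1}(\mathcal U-\mathcal U').$$

Let $\Lambda\ge\gamma$, $V=\phi W^\varepsilon$, and $Y=RS_\Lambda\mathcal F^\varepsilon$. By Lemma 7.1, $Y=S_\Lambda\mathcal D^\varepsilon+o(1)$. Therefore
$$\mathcal L_VY=S_\Lambda\mathcal F^\varepsilon+Q(V,S_\Lambda\mathcal D^\varepsilon)+o(1).$$
The two terms containing $\theta$-derivatives of $\mathcal D^\varepsilon$ form a commutator, which is bounded by (6.3) with $r=0$. Pointwise in $x$, we obtain
$$|\mathcal L_VY|\le C|\mathcal D^\varepsilon|+Ce^{-\gamma h}+o(1)\le C|Y|+C(\gamma/\Lambda)^{s-1}+Ce^{-\gamma h}+o(1).$$
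For large $\gamma$, the term $C|Y|$ is absorbed in (5.8). Letting $\varepsilon\to0$ and using (5.7) and (3.1), we get
$$\|\mathcal D\|_{\mathcal P(\mathcal H)}\le C\Lambda^{C_1}\big((\gamma/\Lambda)^{s-1}+e^{-\gamma h}\big).$$
Choose $\Lambda=e^{\gamma h/(s-1)}$. Since $s-1\ge2C_1$, the right-hand side is at most $C\gamma^{s-1}e^{-\gamma h/2}$. Letting $\gamma\to\infty$ shows that $\mathcal U'=\mathcal U$ for $t<t_0+h/2$. This contradicts the choice of $t_0$. ∎

### 7.4. Conclusion and perspectives

For uniformly stable problems with glancing points of order two, neither small divisors, nor glancing frequencies, nor resonances obstruct leading order geometric optics on a short time interval.

Several questions are not addressed here. The index $s_0$ comes from Lemma 5.3 and is very large. Theorem 4.2 gives no rate of convergence. We have not shown that the approximation persists up to the maximal time of existence of the profile. It would also be natural to apply the clustering argument to uniformly stable shock fronts.

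## Appendix A. Additional proofs

### A.1. Proof of Lemma 5.5

For $r>0$, let
$$m_r(h)=\sup_{|I|=r}\Big(\frac1r\int_I|h|^2\Big)^{1/2},$$
the supremum being over intervals, and let $m_0(h)=\|h\|_{L^\infty}$. Put $k_\ell=\ell^{-1}e^{-|\cdot|/\ell}$. We use the elementary bounds
$$m_\ell\le(r/\ell)^{1/2}m_r\quad(\ell\le r),\qquad\|k_\ell*h\|_{L^\infty}\le Cm_\ell(h).$$

Consider the union of the open intervals $(K^{-4}\ell,K^4\ell)$, $\ell\in\mathcal S$. It has $J'\le J$ components, and the ratio of the endpoints of each is at most $K^{8J}$. Let $r_1>\dots>r_{J'}$ be their right endpoints, and let $r_{J'+1}=0$.

For $j\le J'$, each $\ell\in\mathcal S$ satisfies either $\ell\le K^{-4}r_j$ or $\ell\ge K^4r_j$. For every $j\le J'+1$, an element $\ell>r_j$ lies in a component with right endpoint $r_i$, $i<j$. Hence
$$m_\ell(h)\le K^{4J}\max_{i<j}m_{r_i}(h)\qquad\text{if }\ell\in\mathcal S,\ \ell>r_j.\tag{A.1}$$
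We define
$$[h]=\max_{1\le j\le J'+1}K^{-(4J+2)(j-1)}\,m_{r_j}(h).$$
This norm is monotone and satisfies the required comparison with $\|h\|_{L^\infty}$.

Let $h=w+f$, $j\le J'$ and $r=r_j$. Let $I$ be an interval of length $r$, and let $\chi=(1-\operatorname{dist}(\cdot,I)/r)_+$. The support $I^*$ of $\chi$ has length $3r$. We estimate the contribution of each $\ell\in\mathcal S$ to $\|k_{\mathcal S,\chi}h\|_{L^2}$.

If $\ell\le K^{-4}r$, we use
$$|\chi(x)-\chi(x')|\le r^{-1}|x-x'|\,\big(\mathbf 1_{I^*}(x)+\mathbf 1_{I^*}(x')\big).$$
By Minkowski's inequality, the contribution is at most $C(\ell/r)\sqrt r\,m_r(h)$.

If $\ell\ge K^4r$, we use $|\chi(x)-\chi(x')|\le\chi(x)+\chi(x')$. The contribution is at most
$$\|\chi\|_{L^2}\|k_\ell*h\|_{L^\infty}+\|k_\ell\|_{L^2}\|\chi h\|_{L^1}\le C\sqrt r\,\big(m_\ell(h)+\sqrt{r/\ell}\;m_r(h)\big).$$

Condition 2 and (A.1) therefore give
$$m_{r_j}(w)\le\sqrt3\,m_{r_j}(f)+CJK^{-1}m_{r_j}(h)+CJK^{4J+1}\max_{i<j}m_{r_i}(h).$$
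For $j=J'+1$, the same inequality follows from condition 1 and (A.1). Multiplying by the weights, we obtain
$$[w]\le\sqrt3\,[f]+CJK^{-1}\big([w]+[f]\big).$$
For large $K$ this implies $[w]\le3[f]$. ∎

### A.2. Proof of Lemma 6.1

We use the same letters for the multipliers and for their symbols, extended to $\mathbb R^{d+m}$. The symbol $\mathsf p=Sw$ satisfies $0\le\mathsf p\le w$ and $|\nabla\mathsf p|\le C_rw/\langle\kappa\rangle$.

If $\langle\kappa-\kappa'\rangle\le\langle\kappa'\rangle/2$, the mean value inequality gives
$$|\mathsf p(\kappa)-\mathsf p(\kappa')|\,\langle\kappa'\rangle\le C_r\langle\kappa-\kappa'\rangle\,w(\kappa').$$
Otherwise both $\langle\kappa\rangle$ and $\langle\kappa'\rangle$ are at most $3\langle\kappa-\kappa'\rangle$, and
$$|\mathsf p(\kappa)-\mathsf p(\kappa')|\,\langle\kappa'\rangle\le C_r\,w(\kappa-\kappa')\langle\kappa'\rangle\le C_r\langle\kappa-\kappa'\rangle^{r+1}w(\kappa').$$
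Estimates (6.2) and (6.3) follow from Young's inequality and from $\|\langle\kappa\rangle\hat f\|_{L^1}\le C|f|_{s_*}$.

For the last assertion, write $W=W'+W''$, where $W'$ contains the frequencies $\langle\kappa\rangle\le M$. Both parts are real and small in the maximum norm. Moser's composition estimate gives
$$|w\,b_j(\phi W')|\le|b_j(\phi W')|_r\le C_r|W'|_r\le C_r|wW|.$$
The mean value inequality gives
$$\big|w\big(b_j(\phi W)-b_j(\phi W')\big)\big|\le CM^r|W''|\le C|wW|.$$
Adding these two bounds concludes the proof. ∎
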